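\documentclass[10pt]{amsart}
\usepackage{amssymb}
\usepackage[all]{xy}
\numberwithin{equation}{section}

\newtheorem{thm}{Theorem}[section]
\newtheorem{lem}[thm]{Lemma}
\newtheorem{prop}[thm]{Proposition}
\theoremstyle{definition}
\newtheorem{defn}[thm]{Definition}
\newtheorem{rem}[thm]{Remark}
\newtheorem{const}[thm]{Construction}

\def\ZZ{\mathbb{Z}}
\def\QQ{\mathbb{Q}}
\def\FF{\mathbb{F}}
\def\GG{\mathbb{G}}
\def\cC{\mathcal{C}}
\def\cD{\mathcal{D}}
\def\cF{\mathcal{F}}
\def\cL{\mathcal{L}}
\def\cO{\mathcal{O}}
\def\cX{\mathcal{X}}
\def\fm{\mathfrak{m}}
\def\fa{\mathfrak{a}}
\def\fin{\mathrm{fin}}
\DeclareMathOperator{\Pic}{Pic}
\DeclareMathOperator{\Perf}{Perf}
\DeclareMathOperator{\Tot}{Tot}
\DeclareMathOperator{\Ext}{Ext}
\DeclareMathOperator{\Tor}{Tor}
\DeclareMathOperator{\Hom}{Hom}
\DeclareMathOperator{\Sym}{Sym}
\DeclareMathOperator{\Alt}{Alt}
\DeclareMathOperator{\THH}{THH}
\DeclareMathOperator{\TC}{TC}
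\DeclareMathOperator{\BSL}{BSL_1}
\DeclareMathOperator{\fib}{fib}
\DeclareMathOperator{\cofib}{cofib}
\DeclareMathOperator{\coker}{coker}
\DeclareMathOperator{\len}{length}

\begin{document}

\title{On the finite spectra in Hopkins' Picard groups}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
We determine which invertible $K(2)$-local and $E(2)$-local spectra at the prime $3$ are localizations of finite spectra. Exactly three of the nine exotic elements are: they are the powers of a $17$-cell complex whose $BP$-homology is the ideal $(3,v_1,v_2)^2$. The obstruction which excludes the other six exists at every odd prime. If $n^2\leq 2p(p-1)$ and $n\neq p-1$, it shows that a finite spectrum which is $K(n)$-locally invertible is $K(n)$-locally a sphere. At height $p-1$ it shows that at most $p$ exotic elements come from finite spectra.
\end{abstract}

\maketitle

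\section{Introduction}

A finite spectrum which is invertible for the smash product is a sphere. The question changes if we only ask for invertibility after localization. Fix a prime $p$ and let $\Pic_n$ be the Picard group of the $K(n)$-local category. By \cite{HMS}, a finite spectrum $X$ defines an element of $\Pic_n$ exactly when $K(n)_\ast X$ has dimension one. We then say $X$ has {\it rank one}. Morava $E$-theory cannot tell such an $X$ from a sphere, so after a suspension $L_{K(n)}X$ lies in the subgroup $\kappa_n\subseteq\Pic_n$ of exotic elements. We write $\kappa_n^\fin$ for the set of exotic elements obtained in this way.

The first exotic element was found by this route. At $p=2$ the group $\kappa_1\cong\ZZ/2$ is generated by a three-cell complex, the dual of the question mark complex, whose $BP$-homology is the ideal $(2,v_1)$. Later constructions are of a different nature. At $p=3$, following work of Kamiya and Shimomura \cite{KS}, Goerss, Henn, Mahowald and Rezk \cite{GHMR} proved
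$$
\kappa_2\cong\ZZ/3\times\ZZ/3 .
$$
One factor is generated by a spectrum $P$, which Goerss and Henn \cite{GH} characterized by the equivalence $P\wedge V(1)\simeq\Sigma^{48}L_{K(2)}V(1)$. It is detected by $E_2^{hG_{24}}$, and it is the exotic factor in the Brown--Comenetz dual of the $K(2)$-local sphere. The other factor consists of the ``truly exotic'' elements, which $E_2^{hG_{24}}$ does not detect. All of these are built as homotopy limits of infinite spectra, and the problem of finding finite models is left open in \cite[Remark 5.10]{GHMR}. Our first result settles it.

\begin{thm}\label{main-3} Let $p=3$.
\begin{enumerate}
\item There is a finite spectrum $Y$ with $17$ cells such that
$$
BP_\ast Y\cong(3,v_1,v_2)^2\qquad\text{and}\qquad L_{K(2)}Y\simeq P .
$$
\item An element of $\kappa_2$ is the localization of a finite spectrum if and only if it is a power of $P$. In particular, no non-trivial truly exotic element has a finite model.
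\item In the Picard group $\Pic(\cL_2)\cong\ZZ\times\ZZ/3\times\ZZ/3$ of the $E(2)$-local category, the localizations of finite spectra form the subgroup of index $3$ generated by $L_2S^1$ and $L_2Y$.
\end{enumerate}
\end{thm}

The negative half comes from a general principle. Let $X$ have rank one, with its rational homology in degree $0$. The homology of $X$ in Morava $E$-theory of height $n+1$ differs from that of $S^0$ by modules of finite length, and the alternating sum of these lengths is an integer $\chi(X)$; see Definition \ref{chi-def}. For example, $\chi(Y)=4$. We will show that this one integer controls the position of $X$ in $\kappa_n$ through a long range. At $p=3$ and $n=2$ the formula is $L_{K(2)}X\simeq P^{\wedge\chi(X)}$.

\begin{thm}\label{main-p} Let $p$ be odd and suppose $n^2\leq 2p(p-1)$.
\begin{enumerate}
\item If $n\neq p-1$, every finite spectrum of rank one is $K(n)$-locally a sphere.
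\item If $n=p-1$, then $\kappa_n^\fin$ is a group of order $1$ or $p$, and $L_{K(n)}X$ depends only on $\chi(X)$.
\end{enumerate}
\end{thm}

For comparison, the usual sparseness argument proves part (1), and indeed that $\kappa_n=0$, when $n^2\leq 2p-2$. Thus for finite spectra the range of heights grows from about $\sqrt{2p}$ to about $\sqrt2\,p$. Theorem \ref{all-heights} is a version for all heights.

Here is the idea. If there were a determinant from the algebraic $K$-theory of a commutative ring spectrum to its Picard spectrum, a finite complex would be locally a sphere, since it would be the product of the determinants of its cells. There is no such determinant in general; see \cite{ADR}. However, there is one on the $K$-theory of a ring relative to $\pi_0$, in a range of degrees. Using it, we show that the class of $X$ in $\kappa_n$ is an additive function of the torsion comodules which separate $BP_\ast X$ from $BP_\ast$. By Landweber's filtration theorem, all such comodules are built from suspensions and quotients of the single comodule $BP_\ast/(p,\ldots,v_n)$.

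Several ingredients are borrowed. Detecting exotic elements by differentials goes back to \cite{HovSad} and \cite{KS}. Euler characteristics of this kind were studied for acyclic complexes by Hovey and Strickland \cite{HS} and by Levy \cite{Levy}. The determinant of Section 3 is modeled on Brun's comparison of relative $K$-theory with cyclic homology \cite{Brun}. Construction \ref{nu} is a form of Pstr\k{a}gowski's synthetic analogue \cite{Pst}, and Lemma \ref{cyclic} is a variant of the calculation of Adams operations with supports in \cite{GS} and \cite{BMTW}. The closest precedent for $Y$ that we know is the observation in \cite{IS} that the Toda complex $\Sigma^{-21}V(1\frac12)$ is an exotic form of the $E(2)$-local Moore spectrum.

The general theory occupies Sections 3 and 4. The complex $Y$ is constructed in Section 5, which does not depend on them, and the two theorems are proved in Section 6.

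\section{Background}

From now on $p$ is odd, $q=2p-2$, $n\geq1$, and all spectra are $p$-local. We write $E=E_n$ for Morava $E$-theory, $\GG_n$ for the extended Morava stabilizer group, and $I_m=(p,v_1,\ldots,v_{m-1})\subseteq BP_\ast$, with $I_0=0$.

\subsection{Exotic elements}

For $Z\in\kappa_n$, an isomorphism $E_\ast\cong E_\ast Z$ of twisted $\GG_n$-modules gives a class $\iota_Z$ in the $E_2$-term of the Adams--Novikov Spectral Sequence
$$
H^s(\GG_n,E_tZ)\Longrightarrow\pi_{t-s}Z .
$$
It is well defined up to $\ZZ_p^\times$, and $Z$ is trivial if and only if $\iota_Z$ is a permanent cycle. Let $F^r\kappa_n$ be the subgroup of those $Z$ with $d_s\iota_Z=0$ for all $s<r$. This is the {\it descent filtration} of \cite{BBGHPS}.

\begin{prop}\label{vanish} If $n^2\leq pq$, then $F^{pq+1}\kappa_n=0$.
\end{prop}

\begin{proof} If $p-1$ does not divide $n$, then $H^s(\GG_n,E_\ast)=0$ for $s>n^2$. Otherwise the inequality forces $n=p-1$. For $p=3$, it is shown in \cite[Corollary 4.7]{GHMR} that $d_5\iota_Z=0$ implies that $Z$ is trivial. For $p\geq5$, the descent filtration on $\kappa_{p-1}$ has length at most $n^2$ by \cite[Theorem B]{BLLLSZ}.
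\end{proof}

\subsection{Finite spectra of rank one}

We use two theorems of Landweber \cite{Land}. Every finitely presented $BP_\ast BP$-comodule has a finite filtration whose quotients are suspensions of comodules $BP_\ast/I_m$; and $E_\ast\otimes_{BP_\ast}(-)$ is exact on comodules. Call a finitely presented comodule {\it negligible} if only indices $m>n$ occur. Equivalently, it is killed by a power of $I_{n+1}$; equivalently, it is killed by $E_\ast\otimes_{BP_\ast}(-)$.

If $X$ has rank one, then $E_\ast X$ is free of rank one \cite{HMS}, so $H_\ast(X;\QQ)$ has dimension one. We call $X$ {\it normalized} if this homology is in degree $0$.

\begin{lem}\label{phi} If $X$ is normalized of rank one, there is a map of comodules $\varphi:BP_\ast X\to BP_\ast$ with negligible kernel and cokernel. It is unique up to $\ZZ_{(p)}^\times$. In particular, $L_{K(n)}X\in\kappa_n$.
\end{lem}

\begin{proof} Rationalization maps $BP_\ast X$ to $BP_\ast\otimes\QQ$. After scaling by a power of $p$, the image is a finitely generated invariant ideal $\fa\subseteq BP_\ast$ not contained in $(p)$. The kernel is finitely presented and $p$-power torsion. Since $E_\ast X$ is torsion-free, the kernel is negligible and $\fa E_\ast\cong E_\ast X$ is a principal ideal. As $\fa\not\subseteq(p)$, only indices $m\geq2$ occur in $BP_\ast/\fa$. Thus $\fa E_\ast$ is a principal ideal which is contained in no prime of height one, so it is the unit ideal and $BP_\ast/\fa$ is negligible. Any other $\varphi$ is a rational multiple of this one, and the multiple must be a $p$-local unit.
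\end{proof}

Let $\Lambda=\pi_0E_{n+1}$. This is a regular local ring of dimension $n+1$, with maximal ideal $\fm$ generated by the image of $I_{n+1}$. Negligible comodules give $\Lambda$-modules of finite length.

\begin{defn}\label{chi-def} Let $X$ be normalized of rank one, and let $\varphi_0:(E_{n+1})_0X\to\Lambda$ be induced by $\varphi$. Define
$$
\chi(X)=\len\coker\varphi_0-\len\ker\varphi_0+\len(E_{n+1})_1X .
$$
\end{defn}

\subsection{A sparse form of complex cobordism}

We call a ring spectrum {\it sparse} if its homotopy is concentrated in degrees divisible by $q$. The range in Theorem \ref{main-p} depends on working with sparse $E_\infty$-rings. Let $MUP$ be periodic complex cobordism.

\begin{lem}\label{B} There is a sparse $E_\infty$-ring $B$ with a unit $x\in\pi_qB$, a ring map $B\to MUP$, and a map of homotopy ring spectra $BP\to B$ making $B_\ast$ a non-zero free $BP_\ast$-module.
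\end{lem}

\begin{proof} The $J$-homomorphism is a map of spectra from $ku$ to the Picard spectrum of the $p$-local sphere. It extends over the spectrum obtained from $ku$ by localizing the positive homotopy groups at $p$. Restrict it to the Adams summand in positive degrees and to $(p-1)\ZZ$ in degree $0$, and let $B$ be the Thom spectrum. This is an $E_\infty$-ring mapping to $MUP$. It has a unit in degree $q$, and $B\simeq\bigvee_i\Sigma^{qi}B_0$. Here $B_0$ is the Thom spectrum of the first factor in the Adams splitting $BU_{(p)}\simeq BU'\times BU''$, and $H_\ast B_0$ is free and concentrated in degrees divisible by $q$.

If $g$ is a primitive root modulo $p$, then $\psi^g-1$ is a self-equivalence of $BU''$. By the Adams conjecture, $J$ is null on the space $BU''$. This gives a unital map $MU\to B_0$, so $B_0$ is complex orientable and receives a ring map from $BP$. Then $\pi_\ast B_0$ is a retract of $BP_\ast B_0$, which is free on generators in degrees divisible by $q$. A bounded below projective graded $BP_\ast$-module is free.
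\end{proof}

Through $MUP$ we get maps of homotopy ring spectra $B\to E_n$ and $B\to E_{n+1}$. Form the cosimplicial $E_\infty$-rings
$$
B^j=B^{\wedge(j+1)},\qquad A^j=\tau_{\geq0}B^j,\qquad
\widehat B^j=L_{K(n)}B^j,\qquad \widehat A^j=\tau_{\geq0}\widehat B^j .
$$
Since $\pi_\ast B^j$ is flat over $BP_\ast$, we have $\pi_\ast\widehat B^j=(v_n^{-1}\pi_\ast B^j)^\wedge_{I_n}$. So all of these rings are sparse, and the homotopy groups of $\widehat A^j$ are $p$-complete. Put $\cO^j=\pi_0A^j$ and $\widehat\cO^j=\pi_0\widehat A^j$. There is a square of stable symmetric monoidal $\infty$-categories
$$
\xymatrix@R=15pt{
\cC=\Tot\Perf(A^\bullet)\ar[r]\ar[d]&\cD=\Tot\Perf(\cO^\bullet)\ar[d]\\
\widehat\cC=\Tot\Perf(\widehat A^\bullet)\ar[r]&\widehat\cD=\Tot\Perf(\widehat\cO^\bullet).
}
$$
We call the horizontal functors {\it reduction} and write them as $\cX\mapsto\overline\cX$. The vertical functors are written $\cX\mapsto\widehat\cX$.

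The coface maps of $A^\bullet$ and $\cO^\bullet$ are flat, so an object of $\cD$ has homology groups which are comodules over $(\cO^0,\cO^1)$. By faithfully flat descent along $BP_\ast\to B_\ast$, these are the same as $BP_\ast BP$-comodules concentrated in degrees divisible by $q$. Each $BP_\ast/I_m$ has a finite Koszul resolution, so every finitely presented comodule of this kind is an object of $\cD$. We write $N(1)=N\otimes\pi_qA^\bullet$ for the shift of a comodule by $q$.

Let $\cD_0\subseteq\cD$ consist of the objects with negligible homology, and let $\cC_0\subseteq\cC$ consist of the objects whose reduction is in $\cD_0$. By Landweber's theorem, $\cD_0$ is a thick subcategory closed under tensor products, and it maps to zero in $\widehat\cD$. By Nakayama's lemma, $\cC_0$ maps to zero in $\widehat\cC$. For $N\in\cD_0$ put
$$
\chi(N)=\sum_i(-1)^i\len H_i(N\otimes^L_{\cO^0}\Lambda).
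$$
This is additive. It is $1$ on every shift of $BP_\ast/I_{n+1}$, and $0$ on every shift of $BP_\ast/I_m$ for $m>n+1$. A perfect complex of $\Lambda$-modules with homology of finite length has class $0$ in $K_0(\Lambda)$. Hence
\begin{equation}\label{product-zero}
\chi(N\otimes N')=0\qquad\text{for }N,N'\in\cD_0,
\end{equation}
and the same holds for any two such complexes of $\Lambda$-modules.

\begin{defn} A {\it framed object} is an object $\cX\in\cC$ with a map $\varphi:\overline\cX\to\cO^\bullet$ whose cofiber is in $\cD_0$. We put $\chi(\cX)=\chi(\cofib\varphi)$.
\end{defn}

A tensor product of framed objects is framed, and $\chi(\cX\otimes\cX')=\chi(\cX)+\chi(\cX')$ by (\ref{product-zero}).

\begin{const}\label{nu} Let $X$ be normalized of rank one, and let
$$
\nu X=\tau_{\geq0}(B^\bullet\wedge X).
$$
By flatness of the cofaces, this is a cartesian $A^\bullet$-module. Since $\cO^0=A^0/x$, its reduction is $\tau_{[0,q-1]}(B^\bullet\wedge X)$, with homology $B_iX$ for $0\leq i<q$. These comodules are finitely presented, so the reduction is perfect. A connective module with perfect reduction is perfect, so $\nu X\in\cC$. Lemma \ref{phi} shows that $B_iX$ is negligible for $0<i<q$, and that the composite
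$$
\overline{\nu X}\longrightarrow B_0X\mathop{\longrightarrow}^{\varphi}\cO^\bullet
$$
is a framing. Landweber exactness of $E_{n+1}$ gives $\chi(\nu X)=\chi(X)$. Finally, inverting $x$ in $\nu X$ recovers $B^\bullet\wedge X$.
\end{const}

\section{A relative determinant}

Let $A$ be a connective sparse $E_\infty$-ring. Write $K(A,\pi_0A)$ for the fiber of $K(A)\to K(\pi_0A)$. Let $\BSL(A)$ be the space of invertible $A$-modules $L$ with a trivialization of $L\otimes_A\pi_0A$. It is simply connected, and $\pi_{k+1}\BSL(A)=\pi_kA$ for $k\geq1$. The assignment $L\mapsto[L]-[A]$ is a natural map $\BSL(A)\to\Omega^\infty K(A,\pi_0A)$. Define
$$
U(A)=(\tau_{[q,pq-1]}A)^\wedge_p .
$$

\begin{prop}\label{det} There is a map of spectra $\det:K(A,\pi_0A)\to\Sigma U(A)$, natural in $A$, with the following property. If the homotopy groups of $A$ are $p$-complete, the composite
$$
\BSL(A)\longrightarrow\Omega^\infty K(A,\pi_0A)\longrightarrow\Omega^\infty\Sigma U(A)
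$$
identifies its target with $\tau_{\leq pq}\BSL(A)=\BSL(\tau_{<pq}A)$.
\end{prop}

\begin{proof} In this proof $\THH$, $\TC$ and homotopy orbits are $p$-completed. Filter $A$ multiplicatively by $F^kA=\tau_{\geq qk}A$. This induces an $S^1$-equivariant filtration $F^k=F^k\THH(A)$, for which the cyclotomic Frobenius is a filtered map $F^k\to(F^{pk})^{tC_p}$; see \cite[Section 3 and Appendix A]{AMMN} or \cite[Section 5.18]{Raskin}. The spectrum $F^k$ is $qk$-connective. Since $A$ is sparse, $F^0/F^1=\THH(\pi_0A)$.

The Frobenius of $F^1$ factors through $(F^p)^{tC_p}$, so the Frobenius of the cyclotomic spectrum $F^1/F^p$ is naturally null. The formula of Nikolaus and Scholze \cite{NS} then gives
$$
\TC(F^1/F^p)\simeq\fib\big((F^1/F^p)^{hS^1}\to(F^1/F^p)^{tS^1}\big)\simeq\Sigma(F^1/F^p)_{hS^1}.
$$
As $A$ is commutative, multiplication $\THH(A)\to A^\wedge_p$ is a filtered map, equivariant for the trivial action on the target. It induces $(F^1/F^p)_{hS^1}\to U(A)$. We define $\det$ to be the composite of the cyclotomic trace with these maps:
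\begin{equation}\label{det-def}
K(A,\pi_0A)\to\TC(F^1)\to\Sigma(F^1/F^p)_{hS^1}\to\Sigma U(A).
\end{equation}

We must check that the composite in the statement is an isomorphism on $\pi_{k+1}$ when $k$ is a multiple of $q$ and $q\leq k\leq pq-q$. For a functor $\Phi$, write $\Delta\Phi$ for the fiber of $\Phi(\tau_{\leq k}A)\to\Phi(\tau_{<k}A)$. By naturality it is enough to check that each map becomes an isomorphism on $\pi_{k+1}$ after applying $\Delta$.

By Waldhausen's calculation of the first relative $K$-group (\cite[Proposition 1.2]{Wald}; see \cite[Section 3]{Levy} for ring spectra), $\Delta K$ is $(k+1)$-connective and the inclusion of the units gives
$$
\pi_kA=\mathrm{HH}_0(\pi_0A;\pi_kA)\cong\pi_{k+1}\Delta K .
$$
The first map in (\ref{det-def}) is a $p$-adic equivalence by the theorem of Dundas, Goodwillie and McCarthy \cite{DGM}. The fiber of the second is $\TC(F^p)$. This is $(pq-1)$-connective, because $\TC$ lowers connectivity by at most one \cite[Section 2]{AMMN}. So $\Delta\TC(F^p)$ is $(pq-2)$-connective, which suffices since $q\geq4$ gives $k+1\leq pq-3$. For the third map, $\Delta F^1=\Delta\THH$ is $k$-connective, with $\pi_k$ equal to $\mathrm{HH}_0(\pi_0A;\pi_kA)$, and multiplication maps this group isomorphically to $\pi_kA$. Dividing by $F^p$ and taking homotopy orbits does not change it.
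\end{proof}

\section{The Euler characteristic and the descent filtration}

We now apply the determinant to framed objects. If $\cX$ is framed, then $\varphi$ becomes an equivalence in $\widehat\cD$. So each $\widehat\cX^j$ is free of rank one over $\widehat A^j$, and $(\widehat\cX,\widehat\varphi)$ is a point of $\Tot\BSL(\widehat A^\bullet)$.

\begin{prop}\label{theta} There are a $\ZZ_{(p)}$-module $\Theta$ and an element $\theta\in\Theta$ with the following properties.
\begin{enumerate}
\item If $\cF\in\cC_0$, then $\chi(\overline\cF)\,\theta=0$.
\item If $\cX$ is framed and $\chi(\cX)\,\theta=0$, then the image of $(\widehat\cX,\widehat\varphi)$ in the set $\pi_0\Tot\BSL(\tau_{<pq}\widehat A^\bullet)$ is trivial.
\end{enumerate}
\end{prop}

\begin{proof} Put $U=\Tot U(A^\bullet)$ and $\widehat U=\Tot U(\widehat A^\bullet)$, and let $\Theta=\pi_{-2}\fib(U\to\widehat U)$. Before completion, the spectral sequence for $\pi_\ast U$ has $E_2$-term
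$$
\Ext^{s,t}_{BP_\ast BP}(BP_\ast,BP_\ast),\qquad q\leq t<pq .
$$
This vanishes for $s>t/q$. Hence $\pi_{-1}U=0$, and the boundary map
$$
\partial:\pi_{-1}\widehat U\longrightarrow\Theta
$$
is injective.

For a connective sparse ring $A$, the composite
$$
K(\pi_0A)\longrightarrow\Sigma K(A,\pi_0A)\mathop{\longrightarrow}^{\det}\Sigma^2U(A)
$$
has a natural null-homotopy on $K(A)$. Passing to totalizations gives a diagram
\begin{equation}\label{rows}
\vcenter{\xymatrix@R=15pt{
K(\cC)\ar[r]\ar[d]&K(\cD)\ar[r]\ar[d]&\Sigma^2U\ar[d]\\
K(\widehat\cC)\ar[r]&K(\widehat\cD)\ar[r]&\Sigma^2\widehat U
}}
\end{equation}
with compatible null-homotopies of the two rows. The spectra $K(\cC_0)$ and $K(\cD_0)$ map to the first two vertical fibers. We obtain a homomorphism
$$
w:K_0(\cD_0)\longrightarrow\Theta
$$
which vanishes on the reduction of every object of $\cC_0$. Define $\theta=w(BP_\ast/I_{n+1})$.

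We claim that $w(N)=\chi(N)\theta$ for all $N\in\cD_0$; this will prove (1). Let $N$ be a negligible comodule, and regard it as an $A^\bullet$-module by restriction of scalars. It is cartesian by flatness of the cofaces, and it is perfect because $\cO^0=A^0/x$. The cofiber sequence $\tau_{\geq q}A^\bullet\to A^\bullet\to\cO^\bullet$ shows that its reduction has homology $N$ in degree $0$ and $N(1)$ in degree $q+1$. So it is an object of $\cC_0$, and $w(N)=w(N(1))$. For $m>n$, the comodule $BP_\ast/I_{m+1}$ is the cokernel of the injection $v_m$ from a shift of $BP_\ast/I_m$ to $BP_\ast/I_m$. Hence $w(BP_\ast/I_{m+1})=0$. The shifts of the $BP_\ast/I_m$ with $m>n$ generate $K_0(\cD_0)$, and the claim follows.

Now let $\cX$ be framed. The difference $[\cX]-[A^\bullet]$, together with the path in $K(\widehat\cD)$ given by $\widehat\varphi$, is a class
$$
y\in\pi_0\fib\big(K(\cC)\to K(\widehat\cD)\big).
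$$
The null-homotopies in (\ref{rows}) define a map of squares
$$
\vcenter{\xymatrix@R=15pt@C=15pt{K(\cC)\ar[r]\ar[d]&K(\cD)\ar[d]\\K(\widehat\cC)\ar[r]&K(\widehat\cD)}}
\quad\longrightarrow\quad
\vcenter{\xymatrix@R=15pt@C=15pt{0\ar[r]\ar[d]&\Sigma^2U\ar[d]\\0\ar[r]&\Sigma^2\widehat U}}
$$
which carries $y$ to an element $\delta\in\pi_{-1}\widehat U$. In any square, the fiber of the diagonal maps naturally to the fiber of the bottom row and to the fiber of the right column. In the second square these two maps are the identity and $\partial$. Using the bottom row, we see that $\delta$ is the image of $(\widehat\cX,\widehat\varphi)$ under the totalization of the map in Proposition \ref{det}. In the fiber of the right column, $y$ becomes the class of $\fib\varphi\in\cD_0$. Therefore
$$
\partial\delta=\pm w(\cofib\varphi)=\pm\chi(\cX)\theta .
$$
If this is zero, then $\delta=0$, and Proposition \ref{det} gives (2).
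\end{proof}

To bound the order of $\chi(\cX)\theta$ we need objects of $\cC_0$. Cyclic powers of $\cX$ itself provide them.

\begin{lem}\label{cyclic} Let $\cX$ be framed, let $r<p$ be a prime, and let $e\in\ZZ_{(p)}[C_r]$ be the averaging idempotent. Then $\cF=(1-e)\cX^{\otimes r}$ lies in $\cC_0$, and
$$
\chi(\overline\cF)=(r-1)(r^n-1)\,\chi(\cX).
$$
\end{lem}

\begin{proof} Let $N=\fib\varphi$, so that $\chi(N)=-\chi(\cX)$. The cofiber sequence $N\to\overline\cX\to\cO^\bullet$ gives a $C_r$-equivariant filtration of $\overline\cX^{\otimes r}$. Its $i$th layer is a sum of copies of $N^{\otimes i}$, indexed by the subsets of $C_r$ with $i$ elements. The layer $i=0$ is killed by $1-e$, so $\cF\in\cC_0$. For $0<i<r$ the group permutes the summands freely. Thus the layer $i=1$ contributes $(r-1)\chi(N)$, and the layers $1<i<r$ contribute nothing, by (\ref{product-zero}).

It remains to compute $f(N)=\chi((1-e)N^{\otimes r})$, which we may do over $\Lambda$. The same filtration shows that $f$ is additive on perfect complexes with homology of finite length. So $f(N)=\chi(N)f(k)$, where $k=\Lambda/\fm$. The homology of the derived tensor power $k^{\otimes r}$ is the exterior algebra on $n+1$ copies of the reduced regular representation of $C_r$. Its alternating Brauer character is $0$ at the identity, and at every other element it is
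$$
\prod_{\zeta^r=1,\ \zeta\neq1}(1-\zeta)^{n+1}=r^{n+1}.
$$
The invariants therefore have Euler characteristic $(r-1)r^n$, and $f(k)=-(r-1)r^n$. Adding the two contributions gives the result.
\end{proof}

Define $m(n)=1$ if $p-1$ does not divide $n$. Otherwise let $m(n)$ be the largest power of $p$ dividing $pn$.

\begin{thm}\label{all-heights} Let $p$ be odd and $n\geq1$. Let $X$ and $X'$ be smash products of normalized finite spectra of rank one, and let $c$ and $c'$ be the sums of $\chi$ over their factors. Then $m(n)c\,\theta=0$. If $c\,\theta=c'\theta$, then $L_{K(n)}X$ and $L_{K(n)}X'$ agree in $\kappa_n/F^{pq+1}\kappa_n$. The image of $\kappa_n^\fin$ in this quotient is a cyclic group of order dividing $m(n)$.
\end{thm}

\begin{proof} Let $\cX$ be the tensor product of the framed objects $\nu(-)$ of the factors of $X$, so that $\chi(\cX)=c$. By Lemma \ref{cyclic} and Proposition \ref{theta}(1), $(r^n-1)c\,\theta=0$ for every prime $r<p$. These primes generate $\FF_p^\times$. So if $p-1$ does not divide $n$, one of the numbers $r^n-1$ is prime to $p$. If $p-1$ divides $n$, then $m(n)$ is the exact power of $p$ dividing $(p-1)^n-1$, so for some prime factor $r$ of $p-1$ the number $r^n-1$ is not divisible by $p\,m(n)$. In both cases $m(n)c\,\theta=0$.

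Next suppose $c\,\theta=0$. By Proposition \ref{theta}(2), there is a generator $\iota\in\pi_0\widehat\cX^0$ which lifts to $\pi_0\Tot\tau_{<pq}\widehat\cX^\bullet$. In the spectral sequence of the cosimplicial spectrum $\widehat\cX^\bullet$, the differential $d_s\iota$ has internal degree $s-1$. Hence $d_s\iota=0$ for $s\leq pq$. Inverting $x$ maps $\widehat\cX^\bullet$ to $\widehat B^\bullet\wedge X$, whose spectral sequence is the $K(n)$-local Adams spectral sequence of $X$ based on $\widehat B^0$. The ring map $\widehat B^0\to E$ maps this to the spectral sequence based on $E$, and it sends $\iota$ to an invariant generator of $E_0X$. Thus $L_{K(n)}X\in F^{pq+1}\kappa_n$.

If $c\,\theta=c'\theta$, apply this to $X\wedge(X')^{\wedge(m(n)-1)}$ and to $(X')^{\wedge m(n)}$. We find that $X$ and $X'$ agree in the quotient. Finally, the elements $c\,\theta$ form a submonoid of the cyclic group $\ZZ\theta$ which is killed by $m(n)$. This is a cyclic group of order dividing $m(n)$, and we have just shown that it maps onto the image of $\kappa_n^\fin$.
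\end{proof}

\section{A finite model for $P$}

{\bf In this section $p=3$ and $n=2$.} We write $\sigma$ for the twist map of a smash square. Since $2$ is invertible, there is a splitting $Z\wedge Z\simeq\Sym^2Z\vee\Alt^2Z$ into the eigenspectra of $\sigma$.

The Smith--Toda complex $V(2)$ does not exist at this prime. Our plan is to build what would remain of it after removing the top and bottom cells. That six-cell complex is self-dual, and $Y$ will be its alternating square with the duality class coned off.

\subsection{A self-dual complex with six cells}

We need some standard facts about the Moore spectrum $M$ and about $V(1)$; see \cite{Toda} and \cite{Rav}. The complex $V(1)$ has cells in dimensions $0$, $1$, $5$ and $6$, its identity has order $3$, and $DV(1)\simeq\Sigma^{-6}V(1)$. Since $[\Sigma^4M,M]\cong\ZZ/3$, it is the only complex with these cells whose homology is free over the exterior algebra on $Q_0$ and $Q_1$. There is a class $v\in\pi_{16}V(1)$ with Hurewicz image $v_2$, and it projects to $\pm\beta_1$ on the top cell.

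The group $\pi_{20}V(1)$ is generated by $\beta_1^2$ on the bottom cell. Indeed, $\pi_{20}M$ is generated by $\beta_1^2$ and $v_1^5$, and the Adams map is injective on $\pi_{15}M=\ZZ/3\{v_1^3\alpha_1\}$.

Let $C=V(1)/S^0$ and let $T$ be the $5$-skeleton of $V(1)$. Put
$$
G=\Sigma^{22}DC\simeq\Sigma^{16}T .
$$
A map $h:G\to C$ is the same thing as a class $\tilde h\in\pi_{22}(C\wedge C)$.

\begin{lem}\label{W} There is a map $h:G\to C$ with $\sigma\tilde h=\tilde h$ whose cofiber $W$ satisfies
$$
BP_\ast W\cong\Sigma I_3\oplus\Sigma^{22}BP_\ast .
$$
The projection $W\to\Sigma^{17}T$ sends $v_2\in I_3$ to a generator of $BP_{17}\Sigma^{17}T$.
\end{lem}

\begin{proof} We have $BP_\ast C=\Sigma I_2$ and $BP_\ast G=\Sigma^{16}BP_\ast/I_2\oplus\Sigma^{21}BP_\ast$. Any map $h$ is rationally trivial and $I_2$ is torsion-free, so $BP_\ast h=0$. The even part of the homology of the cofiber is $\Sigma^{22}BP_\ast$. The odd part is $\Sigma H$, for an extension of comodules
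$$
0\to I_2\to H\to\Sigma^{16}BP_\ast/I_2\to0 .
$$
The groups $\Hom$ and $\Ext^1$ of modules from $BP_\ast/I_2$ to $BP_\ast$ vanish. So the inclusion of $I_2$ extends uniquely to a map $H\to BP_\ast$, and by uniqueness this is a map of comodules. On quotients it is multiplication by $\epsilon(h)v_2$ for some $\epsilon(h)\in\FF_3$, and $\epsilon$ is additive in $h$. If $\epsilon(h)\neq0$, then $H\cong I_3$ and the last assertion holds. We therefore need a symmetric $h$ with $\epsilon(h)\neq0$.

The class $v$ extends over $\Sigma^{16}M$. The obstruction to extending it over $\Sigma^{16}T$ lies in $\pi_{20}V(1)$, and this group maps to zero in $\pi_{20}C$. We obtain $h_0:G\to C$ whose restriction to the bottom cell is the image of $v$. Then $\epsilon(h_0)=\pm1$.

For any $h$, let $b(h)\in\pi_{10}S^0=\ZZ/3\{\beta_1\}$ be the composite
$$
S^{16}\to G\to C\to S^6 .
$$
Thus $b(h_0)=\pm\beta_1$. If $\epsilon(h)=0$, the extension splits, so $h$ has Adams--Novikov filtration at least $2$ on the bottom cell. The map $C\to S^6$ has filtration at least $1$, and $\beta_1$ has filtration $2$. Hence $\epsilon(h)=0$ implies $b(h)=0$.

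Now $b(h)$ is the projection of $\tilde h$ to the top cell $S^6\wedge S^6$, on which $\sigma$ has degree $1$. So $\tilde h=\frac12(\tilde h_0+\sigma\tilde h_0)$ has $b(h)=b(h_0)\neq0$, and therefore $\epsilon(h)\neq0$.
\end{proof}

The cells of $W$ are in dimensions $1$, $5$, $6$, $17$, $18$ and $22$.

\begin{lem}\label{j} There is a class $j\in\pi_{23}\Alt^2W$ whose adjoint $\Sigma^{23}DW\to W$ is an equivalence.
\end{lem}

\begin{proof} Let $\Phi=(C\wedge W)\cup(W\wedge C)\subseteq W\wedge W$. There is a $\sigma$-equivariant cofiber sequence
$$
C\wedge C\longrightarrow\Phi\longrightarrow(C\wedge\Sigma G)\vee(\Sigma G\wedge C).
$$
The duality between $C$ and $G$ is a class $\eta\in\pi_{23}(C\wedge\Sigma G)$ with boundary $\pm\tilde h$. So $\eta-\sigma\eta$ has boundary zero and lifts to $j'\in\pi_{23}\Phi$. Let $j$ be the image of $\frac12(j'-\sigma j')$ in $\Alt^2W$. In mod $3$ homology we have $H_\ast W=H_\ast C\oplus H_\ast\Sigma G$, and $H_{23}(C\wedge C)=0$. The Hurewicz image of $j$ is therefore that of $\eta-\sigma\eta$, which is a non-degenerate form.
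\end{proof}

\subsection{The complex $Y$}

\begin{defn} Let $Y=\Sigma^{-2}\cofib(j:S^{23}\to\Alt^2W)$.
\end{defn}

The mod $3$ homology of $\Alt^2W$ has dimension $18$, and $j$ is non-zero in homology. So $Y$ has $17$ cells. They lie in dimensions
$$
0,\ 4,\ 5,\ 8,\ 9,\ 16,\ 17,\ 20,\ 21,\ 21,\ 22,\ 25,\ 26,\ 32,\ 33,\ 37,\ 38 .
$$

\begin{prop}\label{Y-BP} There is an isomorphism $BP_\ast Y\cong I_3^2$. Hence $Y$ is normalized of rank one, and $\chi(Y)=4$.
\end{prop}

\begin{proof} Write $I=I_3$ and $k=BP_\ast/I$. For $s\geq1$ we have $\Tor_s(I,I)=\Tor_{s+2}(k,k)$, which is $\Sigma^{20}k$ if $s=1$ and zero otherwise. The K\"unneth spectral sequence therefore reduces to an exact sequence
$$
0\to BP_\ast W\otimes_{BP_\ast}BP_\ast W\to BP_\ast(W\wedge W)\to\Sigma^{23}k\to0,
$$
in which the first map commutes with $\sigma$. Since $\Sigma I$ is in odd degrees, the alternating part of the first term is $\Sigma^2\Sym^2(I)\oplus\Sigma^{23}I$. Also $\Sym^2(I)=I^2$, because $I$ is generated by a regular sequence. Thus the even part of $BP_\ast\Alt^2W$ is $\Sigma^2I^2$. The odd part is $\Sigma^{23}H'$, where $H'$ contains $I$ and $H'/I$ is either $0$ or $k$.

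As $\Ext^1_{BP_\ast}(k,BP_\ast)=0$, the inclusion of $I$ extends to a map $\psi:H'\to BP_\ast$, and $\psi(j)\in\ZZ_{(3)}$. After inverting $v_1$, the module $BP_\ast W$ is free on two generators and $j$ is $\psi(j)$ times their alternating product. By Lemma \ref{j}, $\psi(j)$ is a unit. So $\psi$ is onto, the induced map $H'/I\to k$ is an isomorphism, and $H'$ is free on $j$.

It follows that $BP_\ast Y\cong I^2$ as modules. Rationalization identifies the coaction with that of the invariant ideal. Finally, $\Lambda/\fm^2$ has length $4$.
\end{proof}

\begin{prop}\label{Y-P} There is an equivalence $L_{K(2)}Y\simeq P$.
\end{prop}

\begin{proof} Let $x_0,x_1,x_5$ be a basis of the mod $3$ homology of $T$. The homology of $\Sym^2T$ has basis $x_0^2$, $x_0x_1$, $x_0x_5$, $x_1x_5$, and $Q_1Q_0(x_1x_5)=\pm x_0^2$. So $\Sym^2T\simeq V(1)$. The projection $W\to\Sigma^{17}T$ gives a map
$$
\Alt^2W\longrightarrow\Alt^2(\Sigma^{17}T)\simeq\Sigma^{34}\Sym^2T\simeq\Sigma^{34}V(1).
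$$
It kills $j$ for dimensional reasons, and so induces $g:Y\to\Sigma^{32}V(1)$. By Lemma \ref{W}, $g$ sends $v_2^2\in I_3^2$ to a generator. Thus $g$ is an element of $\pi_{-32}(DY\wedge V(1))$ with non-zero Hurewicz image in $E$-homology.

By \cite[Theorem 1.1]{GH} we have $P^{-1}\wedge V(1)\simeq\Sigma^{-48}L_{K(2)}V(1)$. So the class $v\in\pi_{16}V(1)$ gives an element of $\pi_{-32}(P^{-1}\wedge V(1))$ with non-zero Hurewicz image as well.

Let $Z$ be either $L_{K(2)}DY$ or $P^{-1}$. Since $H^0(\GG_2,E_\ast/I_2)=\FF_3[v_2^{\pm1}]$, in both cases $v_2^{-2}\iota_Z$ is a permanent cycle for $Z\wedge V(1)$. Write $d_5\iota_Z=\tau(Z)\iota_Z$, with $\tau(Z)\in H^5(\GG_2,E_4)$. The Leibniz rule gives
$$
\tau(Z)\equiv-v_2^2\,d_5(v_2^{-2})\qquad\text{in }H^5(\GG_2,E_4/I_2),
$$
where the differential on the right is that of $V(1)$. The right side does not depend on $Z$.

By the proof of \cite[Proposition 3.1]{GHMR}, $H^5(\GG_2,E_4)$ is an extension of $H^5(G_{24},E_4)$ by $H^1(G_{24},E_4)$, compatibly with reduction modulo $I_2$. Reduction is injective on both of these groups, by that proof and the proof of \cite[Lemma 4.3]{GHMR}. So $\tau(L_{K(2)}DY)=\tau(P^{-1})$. Since $\tau$ is injective on $\kappa_2$ \cite[Theorem 3.5]{GHMR}, the result follows.
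\end{proof}

\section{The computation of $\kappa_n^\fin$}

If the localization of a finite spectrum $X$ lies in $\kappa_n$, then $X$ has rank one. It is also normalized, since the center of $\GG_n$ distinguishes the modules $E_\ast S^d$. So Theorem \ref{all-heights} applies to every element of $\kappa_n^\fin$.

\medskip

{\bf The Proof of Theorem \ref{main-p}.} By Proposition \ref{vanish}, $F^{pq+1}\kappa_n=0$. In the given range $p-1$ divides $n$ only if $n=p-1$. So $m(n)=1$ for $n\neq p-1$, while $m(p-1)=p$. Both statements now follow from Theorem \ref{all-heights}. \qed

\medskip

{\bf The Proof of Theorem \ref{main-3}.} Part (1) is Propositions \ref{Y-BP} and \ref{Y-P}.

For part (2), note that $m(2)=3$ and $\chi(Y)=4$. Theorem \ref{all-heights} gives $12\,\theta=0$, and hence $3\theta=0$. Let $X$ be normalized of rank one, and choose $a\geq1$ with $a\equiv\chi(X)$ modulo $3$. Then $\chi(X)\theta=a\chi(Y)\theta$, so Theorem \ref{all-heights} and Proposition \ref{vanish} give
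$$
L_{K(2)}X\simeq L_{K(2)}Y^{\wedge a}\simeq P^{\wedge\chi(X)} .
$$
Thus $\kappa_2^\fin$ is the group generated by $P$. We have $E_2^{hG_{24}}\wedge P\simeq\Sigma^{48}E_2^{hG_{24}}$ \cite{GH}, and $E_2^{hG_{24}}$ has period $72$. So neither $P$ nor $P^{\wedge2}$ is truly exotic.

For part (3), if $L_2X$ is invertible then $X$ has rank one. Conversely, if $X$ is normalized of rank one, Lemma \ref{phi} gives $E(2)_\ast X\cong E(2)_\ast$ as comodules, so $L_2X$ lies in the group $\kappa(\cL_2)$ of exotic $E(2)$-local elements \cite{HovSad}. By \cite[Theorems 1.1 and 1.2]{GHMR}, $\Pic(\cL_2)\cong\ZZ\times\kappa(\cL_2)$ and the localization map $\kappa(\cL_2)\to\kappa_2$ is an isomorphism. The claim follows from part (2). \qed

\begin{rem} Combining Theorem \ref{main-3} with \cite[Theorem 1.1]{GH}, the Brown--Comenetz dual of $L_{K(2)}S^0$ at $p=3$ is $\Sigma^2S^0\langle\det\rangle\wedge Y$. As at height $1$ and $p=2$, it differs from the algebraic prediction by a finite complex whose $BP$-homology is an invariant ideal.
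\end{rem}

\begin{rem} Some questions remain. For $p\geq5$ we have not decided whether $\kappa_{p-1}^\fin$ has order $1$ or $p$; the construction of Section 5 starts from a fragment of $V(p-1)$, and we have no substitute for it. For $n^2>2p(p-1)$, Theorem \ref{all-heights} says nothing about $F^{pq+1}\kappa_n$. We have also not treated the prime $2$. The integer $m(n)$ is the order of a maximal finite $p$-subgroup of the automorphism group of the Honda formal group, and it would be interesting to know whether $\kappa_n^\fin$ is cyclic of this order at every height.
\end{rem}

\end{document}
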